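\documentclass{amsart}

\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\bH{{\mathbb H}}
\def\Qbar{{\overline{\Q}}}

\def\A{{\mathcal A}}
\def\J{{\mathcal J}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}

\def\h{{\mathfrak h}}
\def\m{{\mathfrak m}}
\def\fsp{{\mathfrak{sp}}}

\def\G{{\Gamma}}
\def\pD{{{}^p\!D}}
\def\pH{{{}^p\!H}}

\newcommand\CH{\operatorname{CH}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Griff{\operatorname{Griff}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Sym{\operatorname{Sym}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

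\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A Connectivity Theorem for the Universal Abelian Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass{Primary 14C25; Secondary 14K10, 14D07, 11F75}

\maketitle

\section{Introduction}

This paper concerns algebraic cycles on a very general abelian variety. On the
moduli space of curves, the cycle $C-C^-$ determines a cohomology class with
coefficients in a symplectic local system. Morita's formula for its square,
proved geometrically by Hain and Reed \cite{hain-reed}, shows that this class
is not zero when $g\ge 3$. On the moduli space of abelian varieties and its
unbranched coverings, such classes are excluded in degrees less than $g$ by
Borel's vanishing theorem \cite{borel,tshishiku}. However, a cycle on a very
general abelian variety is defined only over some branched covering of moduli
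space, and there Borel's theorem can fail, as it does for $\M_3\to\A_3$. We
prove a vanishing theorem which holds on all branched coverings, in almost the
whole of Borel's range. It follows that, on a very general abelian variety of
dimension $g$, every cycle of dimension at least $4\sqrt g$ has the same higher
Abel--Jacobi invariants as a polynomial in divisors.

Fix a level $l\ge 3$, and write $\A$ for the moduli space of complex
principally polarized abelian varieties of dimension $g$ with a level $l$
structure. It is the quotient $\G\backslash\h_g$ of Siegel space, and is smooth
of dimension $n=g(g+1)/2$. Write $\J\to\A$ for the universal abelian variety
and $H$ for the local system of first rational cohomology groups of its fibers.
The Hodge bundle will be denoted by $E$ and its Chern classes by $\lambda_i$.

A partition $\mu=(\mu_1\ge\dots\ge\mu_g\ge 0)$ determines an irreducible
representation of the symplectic group, and hence a local system
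$V_\mu\subset H^{\otimes|\mu|}$. This is a variation of Hodge structure of
weight $|\mu|$ in which the types $(|\mu|,0)$ and $(0,|\mu|)$ both occur. For
$0\le k\le g$ we write $V_k$ for the primitive part of $\Lambda^kH$; its
partition is $(1^k)$. A local system and its pullbacks are denoted by the same
symbol.

\begin{theorem}
\label{main}
Suppose that $U$ is a smooth variety and that $U\to\A$ is a flat morphism. If
$s<|\mu|$ and $s<g-8\sqrt g$, then
$$
H^s(U,V_\mu)=0.
$$
\end{theorem}

The bound does not depend on $U$. For example, $U$ may be any finite unbranched
covering of any Zariski open subset of $\A$. The condition $s<|\mu|$ cannot be
weakened, since $H^{|\mu|}(U,V_\mu)\neq 0$ when $U$ is the $|\mu|$th fiber
power of $\J$.

What we actually prove is the following more precise statement.

\begin{theorem}
\label{precise}
Let $s\ge 0$, and set $b=2\lceil 2\sqrt{s+1}\,\rceil$ and $a=g-b$. Suppose that
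$a\ge s+2$, that $a>b$, and that
\begin{equation}
\label{width}
(\mu_1+\dots+\mu_a)-(\mu_{a+1}+\dots+\mu_g)>s.
\end{equation}
Then $H^j(U,V_\mu)=0$ for all $j\le s$ and all smooth varieties $U$ that are
flat over $\A$.
\end{theorem}

This implies Theorem~\ref{main}. Indeed, if $0\le s<g-8\sqrt g$, then
$\sqrt{s+1}<\sqrt g-4$, so that $b<4\sqrt g-14$ and $a-b>s+2$. The left hand
side of (\ref{width}) is at least $\min(|\mu|,a-b)$.

The prototype of such statements is Nori's connectivity theorem \cite{nori:conn}.
His method is infinitesimal: one shows that the graded quotients of the de~Rham
complex are exact in a range. For $\A$, Nori applied it to normal functions
(see \cite[(14.3)]{hain:normal}). Together with Kostant's theorem, the method
gives $H^s(U,V_k)=0$ when $U\to\A$ is smooth, $s<k$ and $s+k\le g$. We regard
this range as known. It corresponds to cycles of codimension at most $g/2$. The
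required exactness fails as soon as $s+k=g+1$, and when $g=3$ and $g=5$ there
are cycles of codimension $(g+1)/2$ which account for this failure. They were
found by Ceresa \cite{ceresa} and Fakhruddin \cite{fakhruddin}, and in both
cases the Griffiths group has infinite rank \cite{nori:three,fakhruddin}.
Theorem~\ref{precise} shows that this pattern stops when $g$ is large. A
separate argument shows that it stops at once.

\begin{theorem}
\label{middle}
Suppose that $g\ge 6$ and that $U\to\A$ is a smooth morphism. If $s<k\le g$ and
$s+k\le g+1$, then $H^s(U,V_k)=0$.
\end{theorem}

To state the application to cycles, we recall the refined cycle map
\cite{asakura,lewis}. All Chow groups are taken with rational coefficients. Call
a complex principally polarized abelian variety $A$ {\it very general} if its
moduli point lies on no proper subvariety of $\A$ defined over $\Qbar$. Every
cycle on such an $A$ spreads out to a cycle on $\J_U=\J\times_\A U$, where $U$
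is a variety over $\Qbar$, smooth over $\A$, whose function field is a subfield
of $\C$. Taking its class in absolute Hodge cohomology \cite{beilinson} and
passing to the limit over $U$, one obtains a ring homomorphism
$$
\CH^\bullet(A)\to\varinjlim_U H^{2\bullet}_\cH\big(\J_U(\C),\Q(\bullet)\big).
$$
Denote its kernel by $\N^\bullet(A)$. It consists of the cycles whose cohomology
class and higher Abel--Jacobi invariants all vanish. It is expected to be zero:
this follows from the Hodge conjecture together with the conjecture of Bloch and
Beilinson that Abel--Jacobi maps over $\Qbar$ are injective modulo torsion.

\begin{theorem}
\label{cycles}
Let $A$ be a very general principally polarized abelian variety of dimension
$g$. Suppose that $p\le g-4\sqrt g$, or that $g\ge 6$ and $p\le (g+1)/2$. Then
$\CH^p(A)/\N^p(A)$ is spanned by products of $p$ divisor classes.
\end{theorem}

Since $A$ has Picard number one, a homologically trivial polynomial in divisors
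is algebraically trivial. This gives:

\begin{corollary}
For the same $A$ and $p$, the group $\Griff^p(A)\otimes\Q$ is a quotient of
$\N^p(A)$. In particular, the Hodge and Bloch--Beilinson conjectures imply that
homological and algebraic equivalence agree on $\CH^p(A)$. \qed
\end{corollary}

\begin{remark}
\begin{enumerate}
\item Theorems~\ref{main}--\ref{cycles} are unconditional. We do not prove that
$\N^p(A)=0$, and we do not know whether Theorem~\ref{cycles} holds for all $p$
when $g$ is large. The constants $4$ and $8$ have not been optimized.
\item Theorem~\ref{precise} is proved by restricting to a Shimura subvariety
$S_1\times S_2$, where $S_1$ is a Siegel variety of genus $a$ and $S_2$ is
compact of dimension greater than $s$. The Ax--Schanuel theorem allows us to
place it so that the fibers $\{x\}\times S_2$ are almost transverse to the
branch locus. The low degree cohomology of their preimages is then unramified
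over $S_1$, where Borel's theorem applies. On the other hand, the Hodge--Riemann
relations show that no class is lost under restriction.
\item The idea of detecting a class $z$ on a Shimura subvariety by means of the
invariant part of $z\cup\bar z$ is due to Venkataramana \cite{venky}, who
treated compact locally symmetric spaces. The use of Ax--Schanuel theorems to
obtain transversality follows \cite{acz,baldi-urbanik}, and
Proposition~\ref{transverse} is a statement of the geometric Zilber--Pink type
found in the second of these. The varieties $S_2$ are the compact unitary
Shimura varieties that figure in \cite{gmst}. Voisin \cite{voisin} has recently
applied the Ax--Schanuel theorem to the complementary problem of finding the
relations among divisors in $\CH^\bullet(A)$.
\end{enumerate}
\end{remark}

\section{Some Linear Algebra}

By a {\it Siegel variety} of genus $g$ we mean the quotient of $\h_g$ by a
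torsion free arithmetic subgroup of $Sp_{2g}(\Q)$. One of its points is {\it
Hodge generic} if its Hodge group is the whole symplectic group. The remaining
points form the union of the countably many proper special subvarieties. So an
irreducible subvariety with no Hodge generic point lies in a proper special
subvariety. We need two facts about these, and both come from the following
standard lemma.

\begin{lemma}
\label{transvection}
Let $L$ be a complex symplectic vector space and $\m$ the Lie algebra of a
connected reductive subgroup of $Sp(L)$. If $t\in\m$ has rank one, then the
image of $t$ lies in a non-degenerate $\m$-stable subspace $L'$ such that $\m$
maps onto $\fsp(L')$.
\end{lemma}

\begin{proof}
We have $t(x)=\langle x,v\rangle v$ for some $v$. Decompose $L$ into irreducible
submodules, and let $L'$ be one on which $t\neq 0$. It contains $v$. The form is
not zero on $L'$, and so is non-degenerate there. The conjugates of $t$ span an
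ideal of $\m$, and $L'$ is an isotypic module over this ideal. It is irreducible
over the ideal because $t$ has rank one. An irreducible subalgebra of
$\fsp(L')$ generated by elements of rank one is all of $\fsp(L')$
\cite[(5.11)]{deligne:weil}.
\end{proof}

\begin{corollary}
\label{codim}
A proper special subvariety of a Siegel variety of genus $g$ has codimension at
least $g-1$.
\end{corollary}

\begin{proof}
Let $\m\neq\fsp_{2g}$ be the complex Lie algebra of its generic Hodge group. Its
tangent space is $\m^{-1,1}\subset\Sym^2E^\vee$. If this has codimension less
than $g$, it contains an element of rank one, as such elements form a cone of
dimension $g$. The lemma gives an $\m$-stable splitting
$L'\oplus L'^\perp$ with $\dim L'=2c$ and $0<c<g$. It is compatible with the
Hodge decomposition, so $\m^{-1,1}$ has codimension at least $c(g-c)\ge g-1$.
\end{proof}

\begin{corollary}
\label{bounded}
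For each proper special subvariety $Z$ of $\A$ there is an integer $d(Z)$ with
the following property. Suppose that the Hodge structure at some point of $Z$ is
an orthogonal sum $H_1\oplus H_2$, where $\dim H_1>\dim H_2$ and $H_1$ has Hodge
group $Sp(H_1)$. If the polarization is divisible by $d$ on the lattice
$H_2\cap H_\Z$, then $d\le d(Z)$.
\end{corollary}

\begin{proof}
Fix a subdomain of $\h_g$ that uniformizes $Z$, let $G_Z$ be its generic Hodge
group, and lift the given point to this subdomain. The Hodge Lie algebra of the
point has $\fsp(H_1)$ as a simple factor. This factor acts trivially on $H_2$,
since $\dim H_2<\dim H_1$. Thus $G_Z$ contains $Sp(H_1)\times 1$. By
Lemma~\ref{transvection}, the $G_Z$-module $H'$ generated by $H_1$ is
irreducible, non-degenerate and proper. It is the only irreducible submodule of
dimension greater than $g$, so it depends only on $G_Z$. Its orthogonal
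complement is non-zero, non-degenerate and contained in $H_2$. Hence $d$ divides
a non-zero integer that depends only on $G_Z$.
\end{proof}

\section{Transversality}

Set $G=Sp_{2g}(\C)$. Siegel space is an open subset of the Lagrangian
Grassmannian $\check\h_g$, on which $G$ acts transitively. Fix a smooth closed
subvariety $M$ of $\check\h_g$ and a smooth locally closed subvariety $Z$ of
$\A$. By an {\it arc} we mean the image of a non-constant holomorphic map from a
disk. Call an arc in $Z$ {\it exceptional} if it has a lift to $\h_g$ which lies
in a translate $\gamma M$, $\gamma\in G$, and at no point of which $\gamma M$ is
transverse to the preimage of $Z$.

\begin{proposition}
\label{transverse}
The exceptional arcs are contained in a finite union of proper special
subvarieties of $\A$.
\end{proposition}

\begin{proof}
Let $\cP\to\A$ be the principal $G$-bundle of symplectic frames of the first
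de~Rham cohomology. It is algebraic, as are its flat connection and the map
$\varphi:\cP\to\check\h_g$ that records the position of the Hodge filtration.
Locally in the analytic topology, $\cP=\h_g\times G$, the map $\varphi$ is
$(x,\gamma)\mapsto\gamma^{-1}x$, and the leaves of the connection are the fibers
of the second projection $\beta$.

We use the Ax--Schanuel theorem in the following form
\cite[Thm.~A]{bcfn}, \cite{bakker-tsimerman}. If $W$ is an irreducible algebraic
subvariety of $\cP$, and if $\Lambda$ is a component of the intersection of $W$
with a leaf such that
$$
\dim W-\dim\Lambda<\dim G,
$$
then the monodromy over the Zariski closure of the image of $\Lambda$ in $\A$ is
not Zariski dense in $G$. When $\dim\Lambda>0$, this Zariski closure contains no
Hodge generic point. Indeed, its connected algebraic monodromy group is
non-trivial, and is normal in its generic Hodge group \cite{andre}.

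Put $Y=\varphi^{-1}(M)$. It is smooth over $\A$, and $\beta|_Y$ is a submersion
whose fibers are open subsets of the translates of $M$. Let $Y_Z$ be the part of
$Y$ that lies over $Z$, and let $\Sigma$ be the critical locus of $\beta|_{Y_Z}$.
It is algebraic because the connection is. It consists of the pairs $(x,\gamma)$
such that $\gamma M$ passes through $x$ and is not transverse to $Z$ there. By
Sard's theorem,
\begin{equation}
\label{sard}
\beta\text{ has rank less than }\dim G\text{ on every submanifold of }\Sigma.
\end{equation}

Exceptional arcs lift to arcs in $\Sigma$ on which $\beta$ is constant. Let $W$
be one of the finitely many irreducible components of the Zariski closure in
$\Sigma$ of the union of all such arcs. Let $W^o$ be the dense Zariski open
subset of $W$ where $W$ is smooth, meets no other component, and $\beta|_W$ has
maximal rank. One of the arcs meets $W^o$. So the fibers of $\beta|_{W^o}$ have
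positive dimension, and by (\ref{sard}) they have codimension less than
$\dim G$. By the Ax--Schanuel theorem, no point of $W^o$ lies over a Hodge
generic point. Thus $W$ maps into a proper special subvariety.
\end{proof}

We can now construct the Shimura subvariety.

\begin{proposition}
\label{shimura}
Suppose that $g=a+b$, where $a>b=2m\ge 4$, and fix an algebraic Whitney
stratification of $\A$. There are a Siegel variety $S_1$ of genus $a$, a smooth
projective variety $S_2$ of dimension $\lfloor m^2/4\rfloor$, a morphism
$\iota:S_1\times S_2\to\A$, and a Zariski closed subset $B$ of $S_1$ such that:
\begin{enumerate}
\item $\iota^\ast H$ is the orthogonal sum of the standard variation $H_1$ over
$S_1$ and the first cohomology $H_2$ of an abelian scheme over $S_2$;
\item $B$ has codimension at least $a-1$;
\item if $x\notin B$, the restriction of $\iota$ to $\{x\}\times S_2$ is
transverse to the strata outside a finite set.
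\end{enumerate}
These properties persist when $S_1$ is replaced by a finite unbranched covering.
\end{proposition}

\begin{proof}
Give $H_2=\Q(\sqrt2,i)^m$ the diagonal hermitian form $h$ with
$\lceil m/2\rceil$ entries equal to $1$ and $\lfloor m/2\rfloor$ entries equal to
$\sqrt2$. The trace of $ih$ makes $H_2$ a symplectic vector space of dimension
$2b$ over $\Q$. The form $h$ is definite at one real place of $\Q(\sqrt2)$, and
has signature $(\lceil m/2\rceil,\lfloor m/2\rfloor)$ at the other. So the
arithmetic subgroups of $SU(h)$ are cocompact, and its symmetric domain
$D_2\subset\h_b$ has dimension $\lfloor m^2/4\rfloor$. This domain is open in a
Grassmannian $M_2\subset\check\h_b$.

Let $H_1$ be a rational symplectic vector space of dimension $2a$. Fix a
Lagrangian subspace $F_0$ of $H_1\otimes\C$ and set
$M=\{F_0\oplus F:F\in M_2\}$. Any isometry $H_1\oplus H_2\cong\Q^{2g}$ imbeds $M$
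in $\check\h_g$, and the set of its $G$-translates does not depend on the
isometry. Each $\{x\}\times D_2$ with $x\in\h_a$ is open in one of these
translates. Apply Proposition~\ref{transverse} to $M$ and to each stratum. This
gives finitely many proper special subvarieties $Z_\alpha$. Choose an integer
$d\ge 2$ larger than all of the $d(Z_\alpha)$.

Let $e_1,\dots,e_g,f_1,\dots,f_g$ be a symplectic basis of $\Z^{2g}$. The vectors
$$
e_j+e_{b+j},\qquad (d-1)f_j+f_{b+j}\qquad(1\le j\le b)
$$
span a primitive sublattice on which the form is $d$ times a unimodular form.
Choose the isometry so that $H_2$ is their rational span. For sufficiently small
arithmetic subgroups $\G_1$ of $Sp(H_1)$ and $\G_2$ of $SU(h)$ we obtain a
morphism of Shimura varieties $\iota:S_1\times S_2\to\A$, where
$S_1=\G_1\backslash\h_a$ and $S_2=\G_2\backslash D_2$. It satisfies (1).

The set of points of $S_1\times S_2$ at which the fiber over $S_1$ is not
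transverse to the strata is constructible, and is closed by Whitney's
condition~(a). Since $S_2$ is projective, the set $B$ of those $x\in S_1$ over
which it is infinite is Zariski closed. This gives (3). If $x\in B$, the image
of $\{x\}\times S_2$ contains an exceptional arc, and therefore meets some
$Z_\alpha$. By Corollary~\ref{bounded} and the choice of $d$, the point $x$ is
not Hodge generic in $S_1$. Now (2) follows from Corollary~\ref{codim}.
\end{proof}

\section{The Cohomology of Siegel Varieties}

In this section we collect three consequences of known results. Throughout,
$S_1$ is a Siegel variety of genus $a\ge 3$. The first combines superrigidity
\cite[\S16]{bms} with Borel's theorem in the form \cite[Thm.~2]{tshishiku}.

\begin{proposition}
\label{borel}
Every local system of finite rank on $S_1$ becomes a sum of local systems
$V_\nu$ on some finite unbranched covering. If $\nu\neq 0$ and $j\le a-2$, then
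$H^j(S_1,V_\nu)=0$. \qed
\end{proposition}

\begin{lemma}
\label{taut}
Suppose that $\sigma<a\le g$. A polynomial $\tau$ in the $\lambda_i$ which is
non-zero in $H^{2\sigma}(\A,\C)$ is also non-zero in $H^{2\sigma}(S_1,\C)$.
\end{lemma}

\begin{proof}
We may assume that $S_1$ is defined by a principal congruence subgroup. Let
$R_a$ be the quotient of $\C[\lambda_1,\dots,\lambda_a]$ by the relation
$c(E)c(E^\vee)=1$. The rings $R_a$ and $R_g$ agree in degree $\sigma$, so
$\tau\neq0$ in $R_a$. By \cite{vdgeer}, the square free monomials form a basis of
$R_a$, this ring imbeds in the cohomology of a smooth toroidal compactification
of $S_1$, and $\lambda_a$ vanishes on each boundary divisor. If $\tau$ vanished
on $S_1$, it would be a sum of Gysin images from the boundary divisors
\cite[(8.2.8)]{deligne:hodge}, and we would have $\lambda_a\tau=0$. This is
impossible, as $\tau$ is a non-zero combination of square free monomials in
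$\lambda_1,\dots,\lambda_{a-1}$.
\end{proof}

Recall that the weights of $H^j(\A,V_\nu)$ are at least $j+|\nu|$.

\begin{proposition}
\label{hodge}
Suppose that $g\ge 4$ and $j<2g-2$. Let $y$ be an element of
$W_{j+|\nu|}H^j(\A,V_\nu)\otimes\C$ of Hodge type $(p,p)$. If $\nu\neq0$, then
$y=0$. If $\nu=0$, then $y$ is a polynomial in the $\lambda_i$.
\end{proposition}

\begin{proof}
The lowest weight part is the image of the intersection cohomology of the Satake
compactification \cite{peters-saito}, and therefore of $L^2$ cohomology
\cite{looijenga,saper-stern}. The map from $L^2$ cohomology, with the Hodge
structure defined by harmonic forms, is a morphism of mixed Hodge structures
\cite[(5.4)]{harris-zucker}. So we may assume that $y$ is an $L^2$ class of type
$(p,p)$.

By \cite{borel-casselman}, $L^2$ cohomology is a sum of relative Lie algebra
cohomology groups of irreducible unitary representations of $Sp_{2g}(\R)$. These
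were determined by Vogan and Zuckerman \cite{vogan-zuckerman}. Each
representation that contributes is attached to a Levi subgroup
$$
U(p_1,q_1)\times\dots\times U(p_e,q_e)\times Sp_{2(g-t)}(\R),
\qquad t=\sum(p_i+q_i),
$$
of which the highest weight $\nu$ is a character. Its cohomology begins in degree
$$
tg-\binom t2-\sum p_iq_i\ \ge\ tg-\binom t2-\frac{t^2}4.
$$
The right hand side is concave in $t$, and is at least $2g-2$ when $t=2$ and
when $t=g$. So only $t=0$ and $t=1$ occur in degree $j$.

If $t=1$, then $V_\nu=\Sym^cH$ for some $c\ge0$, and the representation is a
highest or lowest weight module. Its classes are represented by forms of bidegree
$(g+i,i)$ with values in the $(c,0)$ part of $V_\nu$, or by their conjugates.
They have Hodge type $(g+c+i,i)$ or $(i,g+c+i)$, and so do not contribute to $y$.
If $t=0$, the representation is trivial, $\nu=0$, and the classes are invariant
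forms. These are polynomials in the Chern forms of $E$.
\end{proof}

\section{Proof of Theorem~\ref{precise}}

Let $s$, $a$, $b$ and $\mu$ be as in the theorem, and set $V=V_\mu$. Note that
$b=2m\ge4$ and that $\ell:=\lfloor m^2/4\rfloor>s$.

We first treat pure coefficients. Let $f:X\to\A$ be a projective morphism from a
smooth variety. It need not be surjective. Fix an integer $t$ and set
$$
P=\pH^t(Rf_\ast\Q_X)\quad\text{and}\quad K=P[-n].
$$
By the decomposition theorem \cite{bbd,saito:pure}, $P$ is a semisimple perverse
sheaf which underlies a polarizable Hodge module of weight $t$, and $K$ is a
direct summand of $Rf_\ast\Q_X[t-n]$. The cohomology sheaves of $K$ lie in
degrees $\ge0$. Call an integer $\sigma$ {\it admissible} if
$$
\sigma\le s\quad\text{and}\quad\sigma+t-n\le s.
$$

Choose a Whitney stratification of $\A$ adapted to $K$, and let $S_1$, $S_2$,
$\iota$ and $B$ be as in Proposition~\ref{shimura}. Put $S_1^o=S_1-B$. Set
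$\mu'=(\mu_1,\dots,\mu_a)$ and $\mu''=(\mu_{a+1},\dots,\mu_g)$. Under
$Sp(H_1)\times Sp(H_2)$, a highest weight vector of $V$ generates a direct
summand $V'\otimes V''$ of $\iota^\ast V$. Here $V'$ is the local system on $S_1$
with partition $\mu'$, and $V''$ is a summand of $H_2^{\otimes|\mu''|}$.

\begin{lemma}
\label{lisse}
Let $\pi:S_1^o\times S_2\to S_1^o$ be the projection. For $v\le s$, the sheaf
$$
\cR^v=R^v\pi_\ast(\iota^\ast K\otimes V'')
$$
is a local system.
\end{lemma}

\begin{proof}
The sheaf is constructible and its formation commutes with base change. So it
suffices to show that, for each holomorphic map from a disk $\Delta$ to $S_1^o$,
its stalk at $0$ maps isomorphically to the nearby stalk. Let
$h:\Delta\times S_2\to\A$ be the induced map.

Factor $h$ as its graph, which is locally cut out by $n$ equations, followed by a
smooth projection of relative dimension $\ell+1$. Restriction to a principal
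divisor lowers perverse degrees by at most one. Since $K\in\pD^{\ge n}$, we obtain
$$
h^\ast K\otimes V''\in\pD^{\ge\ell+1}.
$$
Let $\Phi$ be the complex of vanishing cycles of $h^\ast K\otimes V''$ along
$\{0\}\times S_2$, that is, the cone of the map from its restriction to its
nearby cycles. The functor $\Phi[-1]$ is exact for the perverse $t$-structure
\cite[\S10.3]{kashiwara-schapira}, so $\Phi\in\pD^{\ge\ell}$.

Near a point where $\{0\}\times S_2$ is transverse to the strata, the
stratification pulls back to a Whitney stratification whose strata are submersive
over $\Delta$. There $\Phi$ vanishes. So $\Phi$ has finite support, and its
cohomology therefore lies in degrees $\ge\ell$. As $S_2$ is compact, the
specialization map is an isomorphism in all degrees $v<\ell$.
\end{proof}

Since $B$ has codimension at least $2$, these local systems extend to $S_1$. By
Proposition~\ref{borel} we may assume, after replacing $S_1$ by a finite covering,
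that each of them is a sum of local systems $V_\nu$.

\begin{lemma}
\label{vanish}
If $\sigma$ is admissible, then
$H^\sigma(S_1^o\times S_2,\iota^\ast K\otimes V'\otimes V'')=0$.
\end{lemma}

\begin{proof}
By the Leray spectral sequence, it suffices to prove the vanishing of
$H^u(S_1^o,V'\otimes\cR^v)$ when $u+v=\sigma$ and $u,v\ge0$. Since $u\le a-2$ and
$B$ has codimension at least $a-1$, we may replace $S_1^o$ by $S_1$ here. The
local system $V'$ is absolutely irreducible and self-dual. So, by
Proposition~\ref{borel}, it suffices to show that $V'$ is not a summand of
$\cR^v$.

Suppose that it is. Let $X'$ be the fiber product over $S_2$ of
$X\times_\A(S_1\times S_2)$ and the $|\mu''|$th power of the abelian scheme over
$S_2$. It is projective over $S_1$. The sheaf $\cR^v$ is a summand of the sheaf of
cohomology groups of its fibers in degree
$$
w=v+t-n+|\mu''|\le s+|\mu''|.
$$
Over a dense Zariski open subset of $S_1$, these groups form a graded polarizable
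variation of mixed Hodge structure, whose Hodge types $(p,q)$ satisfy
$0\le p\le w$ \cite[(8.2.4)]{deligne:hodge}. The local system $V'$ imbeds in one
of its weight graded quotients $T$, as these are semisimple. By the theorem of
the fixed part, $\Hom(V',T)$ is a Hodge structure and
$$
\Hom(V',T)\otimes V'\to T
$$
is an injective morphism of variations. Since $V'$ has both of the types
$(|\mu'|,0)$ and $(0,|\mu'|)$, it follows that $|\mu'|\le w\le s+|\mu''|$. This
contradicts (\ref{width}).
\end{proof}

\begin{proposition}
\label{pure}
If $\sigma$ is admissible, then $H^\sigma(\A,K\otimes V)=0$.
\end{proposition}

\begin{proof}
Let $I$ be the intermediate extension of $P\otimes V$ to the Satake
compactification $\A^\ast$. It underlies a polarizable Hodge module. The boundary
of $\A^\ast$ has dimension $n-g$, so the cohomology of $I$ with supports in the
boundary vanishes in degrees $\le g-n$. Since $\sigma\le s\le g-2$,
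$$
H^\sigma(\A,K\otimes V)=H^{\sigma-n}(\A^\ast,I).
$$
This is a pure Hodge structure of weight $\sigma-n+t+|\mu|$. The hard Lefschetz
theorem and the Hodge--Riemann relations hold for $H^\bullet(\A^\ast,I)$ and the
ample class $\lambda_1$ \cite[(5.3.1)]{saito:pure}.

Suppose that the group is not zero. After decreasing $\sigma$, which preserves
admissibility, we may choose in its complexification a primitive class $z\neq0$
of pure Hodge type. A polarization of $P$ gives a morphism
$K\otimes K\to\Q_\A(n-t)$ of complexes of mixed Hodge modules \cite{saito:mixed}.
Applying it to $z\cup\bar z$ and removing the Tate twist, we obtain a class
$$
y\in W_{2\sigma+2|\mu|}H^{2\sigma}(\A,V\otimes V)\otimes\C
$$
of Hodge type $(\sigma+|\mu|,\sigma+|\mu|)$.

Let $Q$ be the polarization of $V$. We claim that $Q(y)\in H^{2\sigma}(\A,\C)$ is
not zero. The polarization of $I$ takes $z\cup\bar z$ to a class in
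$H_{2n-2\sigma}(\A^\ast,\C)$. This class is not zero, since $\lambda_1^{n-\sigma}$
does not vanish on it by the Hodge--Riemann relations. The boundary has real
dimension less than $2n-2\sigma$, so the class remains non-zero in the
Borel--Moore homology of $\A$. There it is Poincar\'e dual to $Q(y)$. This proves
the claim.

The variation $V\otimes V$ is a sum of Tate twists of variations $V_\nu$. The
trivial one occurs once, and is spanned by the tensor $Q^\vee$ dual to $Q$. By
Proposition~\ref{hodge},
$$
y=\tau\otimes Q^\vee,
$$
where $\tau$ is a polynomial in the $\lambda_i$. By the claim, $\tau\neq0$ in
$H^{2\sigma}(\A,\C)$.

Now restrict to $S_1^o\times S_2$, and let $\epsilon$ be a flat projection of
$\iota^\ast V$ onto $V'\otimes V''$. By Lemma~\ref{vanish},
$\epsilon(\iota^\ast z)=0$. Hence
$$
0=Q\big((\epsilon\otimes1)\iota^\ast y\big)
=\pm\operatorname{rank}(V'\otimes V'')\cdot\iota^\ast\tau
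$$
in $H^{2\sigma}(S_1^o\times S_2,\C)$. On a slice $S_1\times\{x_2\}$, the bundle
$\iota^\ast E$ is the sum of the Hodge bundle of $S_1$ and a trivial bundle. So
the polynomial $\tau$ vanishes on $S_1^o$. Since $B$ has codimension at least
$a-1>\sigma$, it vanishes on $S_1$. This contradicts Lemma~\ref{taut}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{precise}]
By the spectral sequence of a finite affine covering, we may assume that $U$ is
affine and connected. Let $h:U\to\A$ be the given morphism and $e$ the dimension
of its fibers. Since $\Q_U\in\pD^{\ge n+e}$, we have $Rh_\ast\Q_U\in\pD^{\ge n}$
\cite[(4.2.4)]{bbd}. By the perverse Leray spectral sequence, it is enough to
show that
$$
H^{j-u}(\A,P_0\otimes V)=0
$$
whenever $j\le s$, $u\ge n$, and $P_0$ is a simple constituent of
$\pH^u(Rh_\ast\Q_U)$.

Write $U$ as the complement of a simple normal crossings divisor in a smooth
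variety $\overline U$ that is projective over $\A$. Then $Rh_\ast\Q_U$ is an
iterated extension of complexes $Rf_\ast\Q_X[-i]$, where $i\ge0$ and $X$ is a
component of an intersection of $i$ boundary divisors of $\overline U$. So $P_0$
is a summand of $P=\pH^t(Rf_\ast\Q_X)$ for one such $X$, with $t=u-i$. Put
$\sigma=j-u+n$. Then $\sigma\le s$ and $\sigma+t-n=j-i\le s$. Thus $\sigma$ is
admissible, and the result follows from Proposition~\ref{pure}.
\end{proof}

\section{Proof of Theorem~\ref{middle}}

Here we use the classical principle that a solution of a linear differential
equation can branch only along a characteristic hypersurface. We shall see that
no algebraic divisor in $\A$ is characteristic for the equation satisfied by the
infinitesimal invariant.

Set $V=V_k$ and $r=g-k$. The cotangent bundle of $\A$ is $\Sym^2E$. The graded
quotients of the de~Rham complex of $V$ for the Hodge filtration are made up of
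the bundles
$$
C^{j,m}=\Lambda^j(\Sym^2E)\otimes V^{m,k-m},\qquad
\overline\nabla:C^{j,m}\to C^{j+1,m-1},
$$
where $C^{j,m}$ belongs to $\Gr_F^{j+m}$. Denote the cohomology bundles by
$\K^{j,m}$. Their fibers are the cohomology of the abelian Lie algebra
$\Sym^2E^\vee$ with coefficients in $V$, which is given by Kostant's theorem
\cite{kostant}. It has one irreducible $GL(E)$-summand for each subset $J$ of
$\{1,\dots,g\}$, and this summand has
$$
j=\sum_{i\in J}i,\qquad m=\#\{i\in J:i>r\}.
$$
To find its highest weight $\nu$, put $c_i=i$ for $i\le r$ and $c_i=i+1$ for
$i>r$. The numbers $\nu_i-i$ are the $c_i$ with $i\in J$ and the $-c_i$ with
$i\notin J$, in decreasing order. In particular,
\begin{equation}
\label{kostant}
\K^{j,m}=0\quad\text{if $m\ge1$ and $j\le r$, or if $m\ge2$ and $j\le 2r+2$,}
\end{equation}
and $\K^{r+1,1}$ is irreducible of highest weight $(r+3,1^r,(-1)^{k-1})$.

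\begin{lemma}
\label{symbol}
Suppose that $r\ge2$ and $k\ge2$. If $q\in\Sym^2E_x$ has rank at least $3$, then
$q\wedge{}:\K^{r+1,1}_x\to\K^{r+2,1}_x$ is injective.
\end{lemma}

\begin{proof}
We drop the subscript $x$. The differential $\overline\nabla+q\wedge{}$ computes
the cohomology of $\Sym^2E^\vee$ with coefficients in the twist of $V$ by the
character $q$. This cohomology vanishes, since some element of the Lie algebra
acts invertibly. Filtering by $j+m$, we obtain a spectral sequence which converges
to zero, and has $E_1=\K^{\bullet,\bullet}$ and $d_1=q\wedge{}$. Its differential
$d_i$ takes bidegree $(j,m)$ to $(j+1,m+i-1)$. By (\ref{kostant}), the kernel in
question is the image under $d_2$ of $H^r(\K^{\bullet,0},q\wedge{})$. We show that
this group is zero.

Let $0\to\cS\to E\to\cQ\to0$ be the tautological sequence on the Grassmannian of
$k$-planes in $E$. Since $V^{0,k}=\Lambda^kE^\vee$, the space $C^{j,0}$ generates
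the bundle
$$
\mathcal F^j=\Lambda^j(\Sym^2\cQ)\otimes\det\cS^\vee.
$$
The map $C^{j,0}\to H^0(\mathcal F^j)$ factors through $\K^{j,0}$. To see this,
note that $\overline\nabla$ takes $e\otimes\xi\in E\otimes\Lambda^{k-1}E^\vee$ to
$\sum_i ee_i\otimes(e_i^\vee\wedge\xi)$, and use a basis $e_i$ of $E$ whose first
$k$ elements span $\cS$.

The bundle $\Lambda^j(\Sym^2\cQ)$ is a sum of distinct Schur functors of $\cQ$,
one for each subset of $\{1,\dots,r\}$ with sum $j$. By the Borel--Weil--Bott
theorem, $\mathcal F^j$ has no higher cohomology, and $H^0(\mathcal F^j)$ is a sum
of distinct irreducible representations indexed by the same subsets. The map
$\K^{j,0}\to H^0(\mathcal F^j)$ is onto each of them. Both sides have the same
number of irreducible summands, so it is an isomorphism. Thus
$H^r(\K^{\bullet,0},q\wedge{})$ is the $r$th hypercohomology group of the Koszul
complex $\mathcal F^\bullet$ of the section $q$ of $\Sym^2\cQ$.

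A Koszul complex is exact in degrees less than the codimension of the zero locus.
Here the zero locus consists of the $r$-planes in $E^\vee$ that are isotropic for
$q$. When $q$ has rank $3$, its maximal isotropic subspaces have codimension $2$
and form a one parameter family. So the zero locus has codimension at least
$2r-1>r$. By semicontinuity the same bound holds when $q$ has larger rank.
\end{proof}

\begin{lemma}
\label{conormal}
If $g\ge3$, the conormal vector at a general point of an irreducible divisor in
$\A$ has rank at least $3$.
\end{lemma}

\begin{proof}
Let $Z$ be the smooth locus of the divisor, and suppose that each of its conormal
vectors is a product $e_1e_2$. Let $M\subset\check\h_g$ be the threefold of
Lagrangians that contain a fixed isotropic subspace of dimension $g-2$. We use the
notation of the proof of Proposition~\ref{transverse}, so that
$\dim Y=\dim G+3$. A translate of $M$ through $x$ corresponds to a subspace $\cS$
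of $E_x$ of codimension $2$, and has cotangent space $\Sym^2(E_x/\cS)$. It is
tangent to $Z$ if $e_1\in\cS$, which is a condition of codimension $2$. So $\Sigma$
has a component of dimension at least $\dim G$ that dominates $Z$. By
(\ref{sard}), the fibers of $\beta$ on this component have positive dimension.
Hence the exceptional arcs are Zariski dense in $Z$. This contradicts
Proposition~\ref{transverse} and Corollary~\ref{codim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{middle}]
We have $s\le r+1$. The weights of $H^s(U,V)$ are at least $s+k$. By Hodge
symmetry, it suffices to show that $F^pH^s(U,V)=0$ for some integer
$p\le\lceil(s+k)/2\rceil$. As in \cite{nori:conn}, $F^pH^s(U,V)$ lies in the image
of $\bH^s(U,F^p)$, where $F^p$ now denotes the Hodge filtration of the algebraic
de~Rham complex of $V$ on $U$. Locally, the associated graded complex is the tensor
product of the pullback of $C^{\bullet,\bullet}$ with the exterior algebra on
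$\Omega^1_{U/\A}$. So (\ref{kostant}) gives
$$
\bH^s(U,F^{s+2})=0,\qquad\text{and}\qquad\bH^s(U,F^{s+1})=0\text{ if }s\le r.
$$
This proves the theorem when $s\le r$. It also proves it when $s=r+1\le2$, for
then $k=g+1-s\ge s+3$.

It remains to show that $\bH^s(U,F^{s+1})=0$ when $s=r+1$ and $r\ge2$. By
(\ref{kostant}), this group injects into the space of algebraic sections of the
pullback of $\K^{s,1}$ to $U$. Let $\delta$ be a section in the image. Each point
of $U$ lies on a locally closed subvariety that is \'etale over $\A$. So, to prove
that $\delta=0$, we may assume that $U$ is connected and \'etale over $\A$. We then
view $\delta$ as a finitely many valued algebraic section of $\K^{s,1}$ over $\A$.
It is locally represented by closed forms, and therefore satisfies $D\delta=0$,
where
$$
D:\K^{s,1}\to\K^{s+1,1}
$$
is the first order operator induced by the connection. This operator is
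holomorphic on all of $\A$, and its symbol at $q$ is $q\wedge{}$.

Near a general point of an irreducible divisor in $\A$, choose coordinates $(t,u)$
in which the divisor is $t=0$. Each branch of $\delta$ has a Puiseux expansion
$\sum_\alpha t^\alpha\delta_\alpha(u)$ with exponents bounded below. Suppose that
some exponent that occurs is not a non-negative integer, and let $\alpha$ be the
least such. The coefficient of $t^{\alpha-1}$ in $D\delta$ is
$\alpha\,dt\wedge\delta_\alpha$. It is not zero, by Lemmas~\ref{symbol} and
\ref{conormal}. This is a contradiction, so $\delta$ has neither poles nor
branching in codimension one.

The complement in $\h_g$ of an analytic subset of codimension two is simply
connected. So each branch of $\delta$ extends to a single valued section over such
a complement, and then over $\h_g$ by Hartogs' theorem. It is invariant under a
subgroup of finite index of $\G$. That is, it is a Siegel modular form of weight
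$(r+3,1^r,(-1)^{k-1})$. A Siegel modular form whose weight has a negative entry
vanishes \cite{freitag}. Since $k\ge2$, we conclude that $\delta=0$.
\end{proof}

\section{Proof of Theorem~\ref{cycles}}

Spread the given cycle out to $\J_U$, with $U$ smooth over $\A$. Let $\theta$ be
the class of a symmetric relatively ample line bundle on $\J_U$ that is trivial
along the zero section. By K\"unnemann's Lefschetz decomposition \cite{kunnemann},
there are idempotent relative correspondences $\pi_0,\dots,\pi_g$ of $\J_U$ over
$U$ with the following properties. On the cohomology of the fibers, $\pi_k$ is the
projection onto $V_k$. Pullback along multiplication by $N$ acts as $N^k$ on the
image of $\pi_k$. And each element of $\CH^p(\J_U)$ is a sum of terms
$$
\theta^{p-q}\,\zeta,\qquad\zeta\in\pi_k\CH^q(\J_U),\quad q\le p,\quad 0\le k\le g.
$$
Since $\N^\bullet(A)$ is an ideal, it suffices to consider one such $\zeta$.

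Suppose first that $k\le q$. By Beauville's theorem \cite{beauville}, the
restriction of $\zeta$ to $A$ is zero when $k<q$, and is the Fourier transform of a
zero cycle when $k=q$. The Fourier transform of a point is the exponential of a
class in $\Pic^0A$. So $\zeta|_A$ is a linear combination of $q$th powers of
divisor classes.

Now suppose that $k>q$, and put $s=2q-k$. Then $s<k$ and $s<p$. Applying $\pi_k$
to the exact sequence that describes absolute Hodge cohomology \cite{beilinson}, we
see that $\pi_kH^{2q}_\cH(\J_U(\C),\Q(q))$ is an extension of
$$
\Hom_{\mathrm{MHS}}\big(\Q,H^s(U,V_k)(q)\big)\quad\text{by}\quad
\Ext^1_{\mathrm{MHS}}\big(\Q,H^{s-1}(U,V_k)(q)\big).
$$
So $\zeta|_A$ lies in $\N^q(A)$ provided that $H^j(U,V_k)=0$ for $j\le s$. We may
assume that $s\ge0$.

If $g\ge6$ and $p\le(g+1)/2$, then $s+k=2q\le g+1$, and this vanishing follows from
Theorem~\ref{middle}.

If $p\le g-4\sqrt g$, then $g\ge(2+\sqrt{p+4}\,)^2>p+4\sqrt p+8$. In the notation of
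Theorem~\ref{precise} we have $b<4\sqrt p+2$, and therefore
$$
a>p+6\quad\text{and}\quad a-b>(\sqrt p-2)^2\ge0.
$$
For $\mu=(1^k)$, the left hand side of (\ref{width}) is $k$ when $k\le a$, and is
$2a-k$ when $k>a$. Both numbers exceed $s=2q-k$. So Theorem~\ref{precise} applies,
and the proof is complete. \qed

\begin{thebibliography}{99}

\bibitem{andre}
Y.~Andr\'e: {\it Mumford--Tate groups of mixed Hodge structures and the theorem of
the fixed part}, Compositio Math.\ 82 (1992).

\bibitem{acz}
Y.~Andr\'e, P.~Corvaja, U.~Zannier: {\it The Betti map associated to a section of an
abelian scheme}, Invent.\ Math.\ 222 (2020).

\bibitem{asakura}
M.~Asakura: {\it Motives and algebraic de Rham cohomology}, in The Arithmetic and
Geometry of Algebraic Cycles, CRM Proc.\ Lecture Notes 24, 2000.

\bibitem{bakker-tsimerman}
B.~Bakker, J.~Tsimerman: {\it Functional transcendence of periods and the geometric
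Andr\'e--Grothendieck period conjecture}, Forum Math.\ Sigma 13 (2025), e97.

\bibitem{baldi-urbanik}
G.~Baldi, D.~Urbanik: {\it Effective atypical intersections and applications to orbit
closures}, arXiv:2406.16628.

\bibitem{bms}
H.~Bass, J.~Milnor, J.-P.~Serre: {\it Solution of the congruence subgroup problem for
$SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ.\ Math.\ IHES 33 (1967).

\bibitem{beauville}
A.~Beauville: {\it Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Math.\ Ann.\
273 (1986).

\bibitem{beilinson}
A.~Beilinson: {\it Notes on absolute Hodge cohomology}, Contemp.\ Math.\ 55 (1986).

\bibitem{bbd}
A.~Beilinson, J.~Bernstein, P.~Deligne: {\it Faisceaux pervers}, Ast\'erisque 100
(1982).

\bibitem{bcfn}
D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, J.~Nagloo: {\it A differential approach to
Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{borel}
A.~Borel: {\it Stable real cohomology of arithmetic groups II}, in Manifolds and Lie
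Groups, Progr.\ Math.\ 14, Birkh\"auser, 1981.

\bibitem{borel-casselman}
A.~Borel, W.~Casselman: {\it $L^2$-cohomology of locally symmetric manifolds of finite
volume}, Duke Math.\ J.\ 50 (1983).

\bibitem{ceresa}
G.~Ceresa: {\it $C$ is not algebraically equivalent to $C^-$ in its Jacobian}, Ann.\ of
Math.\ 117 (1983).

\bibitem{deligne:weil}
P.~Deligne: {\it La conjecture de Weil, I}, Publ.\ Math.\ IHES 43 (1974).

\bibitem{deligne:hodge}
P.~Deligne: {\it Th\'eorie de Hodge, III}, Publ.\ Math.\ IHES 44 (1974).

\bibitem{fakhruddin}
N.~Fakhruddin: {\it Algebraic cycles on generic abelian varieties}, Compositio Math.\
100 (1996), 101--119.

\bibitem{freitag}
E.~Freitag: {\it Ein Verschwindungssatz f\"ur automorphe Formen zur Siegelschen
Modulgruppe}, Math.\ Z.\ 165 (1979).

\bibitem{vdgeer}
G.~van der Geer: {\it Cycles on the moduli space of abelian varieties}, in Moduli of
Curves and Abelian Varieties, Aspects Math.\ E33, Vieweg, 1999.

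\bibitem{gmst}
S.~Grushevsky, G.~Mondello, R.~Salvati Manni, J.~Tsimerman: {\it Compact subvarieties
of the moduli space of complex abelian varieties}, arXiv:2404.06009.

\bibitem{hain:normal}
R.~Hain: {\it Torelli groups and geometry of moduli spaces of curves}, in Current
Topics in Complex Algebraic Geometry, MSRI Publ.\ 28, 1995.

\bibitem{hain-reed}
R.~Hain, D.~Reed: {\it Geometric proofs of some results of Morita}, J.\ Algebraic
Geom.\ 10 (2001).

\bibitem{harris-zucker}
M.~Harris, S.~Zucker: {\it Boundary cohomology of Shimura varieties, III}, M\'em.\ Soc.\
Math.\ France 85 (2001).

\bibitem{kashiwara-schapira}
M.~Kashiwara, P.~Schapira: {\it Sheaves on Manifolds}, Springer, 1990.

\bibitem{kostant}
B.~Kostant: {\it Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann.\
of Math.\ 74 (1961).

\bibitem{kunnemann}
K.~K\"unnemann: {\it A Lefschetz decomposition for Chow motives of abelian schemes},
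Invent.\ Math.\ 113 (1993).

\bibitem{lewis}
J.~Lewis: {\it A filtration on the Chow groups of a complex projective variety},
Compositio Math.\ 128 (2001).

\bibitem{looijenga}
E.~Looijenga: {\it $L^2$-cohomology of locally symmetric varieties}, Compositio Math.\
67 (1988).

\bibitem{nori:three}
M.~Nori: {\it Cycles on the generic abelian threefold}, Proc.\ Indian Acad.\ Sci.\ Math.\
Sci.\ 99 (1989).

\bibitem{nori:conn}
M.~Nori: {\it Algebraic cycles and Hodge theoretic connectivity}, Invent.\ Math.\ 111
(1993).

\bibitem{peters-saito}
C.~Peters, M.~Saito: {\it Lowest weights in cohomology of variations of Hodge
structure}, Nagoya Math.\ J.\ 206 (2012).

\bibitem{saito:pure}
M.~Saito: {\it Modules de Hodge polarisables}, Publ.\ RIMS 24 (1988).

\bibitem{saito:mixed}
M.~Saito: {\it Mixed Hodge modules}, Publ.\ RIMS 26 (1990).

\bibitem{saper-stern}
L.~Saper, M.~Stern: {\it $L_2$-cohomology of arithmetic varieties}, Ann.\ of Math.\ 132
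(1990).

\bibitem{tshishiku}
B.~Tshishiku: {\it Borel's stable range for the cohomology of arithmetic groups},
arXiv:1904.04902.

\bibitem{venky}
T.~N.~Venkataramana: {\it Cohomology of compact locally symmetric spaces}, Compositio
Math.\ 125 (2001).

\bibitem{vogan-zuckerman}
D.~Vogan, G.~Zuckerman: {\it Unitary representations with non-zero cohomology},
Compositio Math.\ 53 (1984).

\bibitem{voisin}
C.~Voisin: {\it On the Chow ring of very general abelian varieties and a question of
Pirola}, arXiv:2607.07053.

\end{thebibliography}

\end{document}
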